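\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\N}{\mathcal N}
\newcommand{\hN}{\widehat{\mathcal N}}
\newcommand{\cH}{\mathcal H}
\newcommand{\V}{\mathcal V}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\IN}{\mathrm{IN}}
\newcommand{\DHm}{\mathrm{DH}}
\newcommand{\vt}{v_{\mathrm{triv}}}
\newcommand{\ext}{\chi_{\mathrm{ext}}}

\title[Optimal filtrations]{Non-archimedean $\mu$-entropy and optimal filtrations of polarized varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
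We prove that the non-archimedean $\mu^\lambda$-entropy of every polarized klt pair has an optimizer for every $\lambda\in\R$. It is unique for $\lambda<0$, and there is a canonical one for $\lambda=0$. Every optimizer is a linearly bounded filtration of the section ring, cut out by valuations of bounded log discrepancy. We prove existence, uniqueness and the same regularity for the optimal destabilizer of the normalized Donaldson--Futaki invariant, and show that it is the rescaled limit of the $\mu^\lambda$-optimizers as $\lambda\to-\infty$. This extends Inoue's existence and uniqueness theorem from toric orbifolds to all polarized klt pairs, and establishes his conjecture on the limit in that generality. The proofs are algebraic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results on optimizers}

An unstable vector bundle has a Harder--Narasimhan filtration, and one expects a K-unstable polarized variety to carry a canonical filtration of its section ring in the same way. Donaldson \cite{Don2} proposed to look for it by optimizing the normalized Donaldson--Futaki invariant. Inoue \cite{Ino1,Ino2} proposed the non-archimedean $\mu$-entropy, and solved the resulting problem for toric orbifolds \cite{Ino3}. We solve both problems for all polarized klt pairs. We state the results first and discuss their background afterwards.

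\subsubsection{Setup}

Let $(X,B)$ be a complex projective klt pair of dimension $n\ge1$, with $B$ an effective $\Q$-divisor, and let $L$ be an ample line bundle. Put
\[ K=K_X+B,\qquad \bar s=-n(K\cdot L^{n-1})/(L^n),\qquad R_m=H^0(X,mL). \]

A \emph{norm} on a vector space is a function $\chi$ to $\R\cup\{\infty\}$ which is infinite exactly at $0$, is invariant under nonzero scalars, and satisfies $\chi(s+s')\ge\min\{\chi(s),\chi(s')\}$. A \emph{filtration} is a norm $\chi$ on each $R_m$ such that $\chi(ss')\ge\chi(s)+\chi(s')$ and $|\chi|\le Cm$ on $R_m\setminus0$. Let $\N$ be the set of filtrations.

We write $\chi\wedge\chi'$ for the pointwise minimum, and regard $c\in\R$ as the filtration equal to $mc$ on $R_m\setminus 0$. For a concave nondecreasing function $h$, the formula $h(\chi)=m\,h(\chi/m)$ on $R_m$ defines a filtration. The distribution of the jumping numbers of $\chi/m$ on $R_m$ converges to a probability measure $\DHm_\chi$. We put
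\[ E(\chi)=\int t\,\DHm_\chi,\qquad \|\chi\|^2=\int t^2\,\DHm_\chi,\qquad d_1(\chi,\chi')=E(\chi)+E(\chi')-2E(\chi\wedge\chi'). \]

Let $\hN$ be the Hausdorff completion of $(\N,d_1)$. Normal ample test configurations give a dense subset $\cH$. The space $\hN$ contains all non-archimedean psh metrics of finite energy, and consists of them when $X$ is smooth \cite[Theorem B]{BJ2}. The operation $\wedge$, the measure $\DHm$ and the non-archimedean Mabuchi functional $M$ extend to $\hN$; see section \ref{sec:facts}.

A \emph{state} is an element $\chi\in\hN$ with $\int e^{-t}\DHm_\chi=1$. Following the terminology of \cite{Ino3}, we define its \emph{entropy}, its \emph{internal $\mu$-energy} and its \emph{free $\mu$-energy} at temperature $T\in\R$ by
\[ S(\chi)=\int te^{-t}\,\DHm_\chi,\qquad U(\chi)=\bar s+\int_\R M(\chi\wedge\tau)e^{-\tau}d\tau,\qquad F(T,\chi)=U(\chi)-TS(\chi). \]
We set $F=\infty$ when $S=-\infty$. Any $\chi$ with $\int e^{-t}\DHm_\chi<\infty$ has a unique translate which is a state, and we evaluate $S,U,F$ on that translate.

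Let $A$ be the log discrepancy function of $(X,B)$. For $k>0$, let $\N_k$ be the set of filtrations of the form
\[ \chi(s)=\inf_i\{v_i(s)+mc_i\}\qquad(s\in R_m), \]
where $(v_i)$ is any nonempty family of valuations with $A(v_i)\le k$ and the real numbers $c_i$ are bounded below. We call the elements of $\bigcup_k\N_k$ \emph{Lipschitz filtrations}. They embed in $\hN$.

\subsubsection{Main results}

\begin{thm}\label{A}
Let $(X,B,L)$ be a polarized klt pair and let $T\in\R$. Then $F(T,\bullet)$ attains its minimum on the set of states, and the minimum equals $\inf_{\cH}F(T,\bullet)$. Moreover:
\begin{enumerate}
\item (Regularity) There is $k>0$ such that every minimizer lies in $\N_k$. If $X$ is smooth, every minimizer is a continuous non-archimedean psh metric.
\item (Uniqueness) If $T>0$, there is exactly one minimizing state $\chi_T$.
\item (Conditional uniqueness) If $T=0$, exactly one minimizing state $\chi_0$ has the largest entropy.
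\end{enumerate}
\end{thm}

Donaldson's problem is the case of infinite temperature.

\begin{thm}\label{B}
The functional $G=M+\frac12\|\bullet\|^2$ has a unique minimizer $\ext$ on $\hN$. It is a Lipschitz filtration, and a continuous psh metric if $X$ is smooth. It is zero if and only if $(X,B,L)$ is K-semistable. Otherwise
\[ \inf_{\chi\in\cH\setminus0}\frac{M(\chi)}{\|\chi\|}=\min_{\chi\in\hN,\ 0<\|\chi\|<\infty}\frac{M(\chi)}{\|\chi\|}=-\|\ext\|, \]
and the minimum is attained exactly at the positive multiples of $\ext$.
\end{thm}

\begin{thm}\label{C}
As $T\to\infty$, the filtrations $T\chi_T$ converge uniformly to $\ext$:
\[ \sup_{m\ge1}\ \sup_{s\in R_m\setminus0}\ m^{-1}|T\chi_T(s)-\ext(s)|\longrightarrow0. \]
\end{thm}

Three results replace the convex analysis on the polytope in \cite{Ino3}. First, $M$ is convex along geodesics of filtrations (Theorem \ref{convex}); this gives uniqueness. Second, discarding the valuations of large log discrepancy lowers $M$ by a large multiple of the distance moved (Theorem \ref{trunc}); this is our main estimate, and it gives regularity. Third, $\N_k$ has a Rellich type compactness property (Theorem \ref{compact}); this gives existence, also in the nonconvex range $T<0$.

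We make no claim that the optimizers are finitely generated. For singular $X$ we obtain them as filtrations, and do not prove that their potentials are continuous.

\subsection{What does this mean in K\"ahler geometry?}

\subsubsection{Non-archimedean $\mu$-entropy}

The $\mu^\lambda$-cscK metrics include cscK metrics and K\"ahler--Ricci solitons. They are the critical points of Perelman's $W$-entropy in a K\"ahler class \cite{Ino1}. The algebraic counterpart of Perelman's entropy is the functional $\check\mu^\lambda_{\mathrm{NA}}$, which \cite{Ino2} defines on a subspace $\mathcal E^{\exp}_{\mathrm{NA}}(X,L)\subset\hN$. It involves a moment measure $\int e^{-t}\mathcal D_\f$ and an energy $E^{K_X}_{\exp}$. By the tomographic description in \cite{Ino2}, these contribute, up to normalization, the integrals against $e^{-\tau}d\tau$ of the entropy and Ricci energy terms of $M(\f\wedge\tau-\tau)$. Thus for $B=0$,
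\[ \check\mu^\lambda_{\mathrm{NA}}=-2\pi F(-\lambda/2\pi,\bullet)+\text{const}. \]
For every polarized manifold, Theorem \ref{A} therefore solves the maximization problem posed in \cite{Ino2}.

\subsubsection{The toric case}

Let $(X,B,L)$ be toric, with polytope $P$ and boundary measure $d\sigma$. The torus invariant Lipschitz filtrations are given on monomials by $\chi(s_x)=-mq(x/m)$, with $q$ a Lipschitz convex function on $P$. For these,
\[ M(\chi)=|P|^{-1}\Big(\int_{\partial P}q\,d\sigma-\bar s\int_Pq\,dx\Big). \]
This is Donaldson's formula \cite{Don1} when $q$ is rational piecewise affine. It extends by approximation with bounded gradients, because $A$ is continuous on the toric valuations. Hence $S$, $U$, $F$ are the functionals of \cite{Ino3}, evaluated at $u=e^q$.

For $T>0$, uniqueness makes $\chi_T$ torus invariant, so it is the $\mu$-canonical distribution $u_T^{\mathrm{can}}$ of \cite{Ino3}. That paper conjectures that $T\log u_T^{\mathrm{can}}$ converges in $L^2$ to Sz\'ekelyhidi's optimal destabilizer. For toric varieties, Theorem \ref{C} proves this with uniform convergence.

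\subsubsection{Related works}\

$\bullet$ \textit{K\"ahler--Ricci solitons.} For Fano varieties, optimal degenerations were constructed and shown to be unique in \cite{CSW,DS,HL,BLXZ}. The problem there reduces to a single valuation, which is not expected for a general polarization.

$\bullet$ \textit{Extremal metrics.} Sz\'ekelyhidi \cite{Sze} found the optimal destabilizer of a toric variety as a convex function in $L^2$; see \cite{LSY} for recent work. For smooth $X$, Xia \cite{Xia1} found it as a geodesic ray in $\mathcal E^2$, which comes from a non-archimedean metric of finite energy by Li \cite{Li}. Theorem \ref{B} shows that the non-archimedean optimizer is an actual linearly bounded filtration, and allows singularities. For smooth $X$ and $B=0$, Hisamoto's proof \cite{His} of Donaldson's conjecture identifies $\|\ext\|$, up to normalization, with the infimum of the Calabi functional.

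$\bullet$ \textit{The Mabuchi functional.} For smooth $X$, convexity of $M$ can be obtained analytically from \cite{BB} and the slope formula of \cite{BJ4}. Our algebraic proof uses Musta\c t\u a's summation argument \cite{Mus}, in the spirit of Xu--Zhuang \cite{XZ}, and the passage from adjoint to pluri-adjoint bundles of Berndtsson--P\u aun \cite{BP}. Envelopes of $\f+\e A$ were introduced by Xia \cite{Xia2}, and Proposition \ref{flow} is a variant of a formula of Darvas--Zhang \cite{DZ}. Trusiani \cite{Tru} proved the regularization conjecture for the non-archimedean entropy. In Proposition \ref{reg} we derive the version we need from \cite{BCHM}.

$\bullet$ \textit{A priori estimates and limits.} The test function in our truncation is modelled on the maximum principle of Chen--Cheng \cite{CC}. Our compactness argument extends the generic limit method of Blum--Jonsson \cite{BlJ}, and uses ultrapowers as in \cite{dFM}.

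\section{Convex analysis on filtrations}

The letters $C,c$ in estimates denote positive constants which may change from line to line. Unless stated otherwise, they depend only on $(X,B,L)$. The number $\e>0$ is always small and rational. We fix an integer $\kappa>0$ such that $\Theta=\kappa L-K$ is ample.

\subsection{Basic estimates}

\subsubsection{Pluripotential theory}\label{sec:facts}

We recall the facts we use. They hold for any ample $\Q$-line bundle in place of $L$, with $m$ sufficiently divisible.

The function $A$ is lower semicontinuous (lsc) and homogeneous on the compact Berkovich space $X^{\mathrm{an}}$. The set $\V=\{A<\infty\}$ is dense and consists of valuations \cite[Appendix A]{BJ3}. The sets $\V_k=\{A\le k\}$ are compact. By \cite{BlJ}, there is $\alpha>0$ with $v(s)\le mA(v)/\alpha$ for all $s\in R_m\setminus0$.

For $\chi\in\N$, a nonempty set $\Sigma\subset\V$ and a function $g:\Sigma\to\R$ bounded below, put
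\[ \f_\chi(v)=\sup_{m,\ s\in R_m\setminus0}\frac{\chi(s)-v(s)}m,\qquad \IN_\Sigma(g)(s)=\inf_{v\in\Sigma}\{v(s)+mg(v)\}. \]
We call $\f_\chi$ the \emph{potential} of $\chi$. We omit $\Sigma$ if $\Sigma=\V$, and write $\IN^{L'}$ when another polarization $L'$ is used. The potential of $\IN_\Sigma(g)$ is at most $g$ on $\Sigma$, and $\chi\le\IN_\Sigma(\f_\chi)$. Hence $\chi=\IN_{\V_k}(\f_\chi)=\IN(\f_\chi)$ for $\chi\in\N_k$.

We identify the elements of $\cH$ with their potentials, the rational Fubini--Study functions. For $\chi\in\N$, the functions
\[ \f^{(d)}_\chi(v)=d^{-1}\max_{s\in R_d\setminus0}\{\lfloor\chi(s)\rfloor-v(s)\} \]
lie in $\cH$ for large $d$. As $d$ becomes more divisible, they increase to $\f_\chi$ and converge to $\chi$ in $d_1$ \cite{BJ2}.

By a \emph{model} we mean a $\C^*$-equivariant projective log resolution $\rho:Y\to X\times\A^1$ of $(X\times\A^1,B\times\A^1+X\times0)$. We write $z$ for the coordinate of $\A^1$, and define $\Gamma$ by
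\[ K_Y+\Gamma=\rho^*(K_{X\times\A^1}+B\times\A^1+X\times0). \]
A component of $\{z=0\}$ with multiplicity $m_i$ gives a valuation $v_i\in\V$, and its coefficient in $\Gamma$ is $1-m_iA(v_i)$ \cite{BHJ}. A $\Q$-divisor supported on $\{z=0\}$ defines a \emph{PL function} $f$, and its coefficients are $m_if(v_i)$. The infimum defining $\IN(f)$ can be computed on the $v_i$, and the inequality $f\le A$ can be checked on them. In particular $\cH\subset\bigcup_k\N_k$. PL functions are rational multiples of differences of elements of $\cH$, and are dense in $C^0(X^{\mathrm{an}})$ \cite{BJ1}. So the integral of an lsc function against a Radon probability measure is the supremum of the integrals of the PL functions below it.

Let $\f\in\cH$ be given by a compactified test configuration $\bar{\mathcal L}$ dominating $X\times\mathbb P^1$. For a class $\theta$ on $X$, put $E_\theta(\f)=(\theta\cdot\bar{\mathcal L}^n)/(L^n)$. This is nondecreasing in $\f$ if $\theta$ is ample, and $E_L(\f)=(n+1)E(\f)-\int\f\,\MA(\f)$. The energy of a Radon probability measure $\mu$ is $\|\mu\|_L=\sup_{\f\in\cH}\{E(\f)-\int\f\,d\mu\}$. The supremum is attained at $\f$ if $\mu=\MA(\f)$. We have $\|\delta_v\|_L\le A(v)/\alpha$. We put $b(\chi)=\f_\chi(\vt)$ and $J=b-E$. The following results are due to Boucksom and Jonsson.

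\begin{itemize}
\item[(P1)] The operator $\MA$ extends continuously to $\hN$, with values in the measures of finite energy with their strong topology. Strong convergence means weak convergence together with convergence of the energy. Moreover $\|\MA(\chi)\|_L\le nJ(\chi)\le Cd_1(\chi,0)$. See \cite[Theorem B and \S5]{BJ2}.
\item[(P2)] On $d_1$-bounded subsets of $\cH$, the maps $E_\theta$ and $(\f,\psi)\mapsto\int\psi\,\MA(\f)$ are uniformly continuous. So is the inclusion into $L^1(\mu)$, uniformly over $\mu$ of bounded energy. These are the H\"older estimates of \cite{BJ1}, \cite[\S5]{BJ2} and \cite[\S2]{BJ3}.
\item[(P3)] For $\mu=\MA(\chi)$, the quotient $(\|\mu\|_{L+\e K}-\|\mu\|_L)/\e$ is at most $C\|\mu\|_L$ in absolute value, and tends to $E_K(\chi)+\bar sE(\chi)$ as $\e\to0$. See \cite[Theorem A and \S2]{BJ3}.
\end{itemize}

By (P2), $E_\theta$ extends continuously to $\hN$. Applying (P2) to Dirac masses, we see that each $\chi\in\hN$ has a potential $\f_\chi:\V\to\R$ which is continuous on each $\V_k$, and that $d_1$-convergence implies uniform convergence of potentials on $\V_k$. The function $r\mapsto\f_\chi(rv)$ is continuous, convex and nonincreasing on $[0,\infty)$, and
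\begin{equation}\label{izumi}
0\le b(\chi)-\f_\chi\le A/\alpha .
\end{equation}

Suppose that $\chi_j\to\chi$, $\chi_j'\to\chi'$ and $\mu_j\to\mu$ strongly, with all measures carried by $\V$. Then for Lipschitz $\Phi:\R^2\to\R$,
\begin{equation}\label{limit}
\int\Phi(\f_{\chi_j},\f_{\chi'_j})\,d\mu_j\to\int\Phi(\f_\chi,\f_{\chi'})\,d\mu .
\end{equation}
Indeed, by (P2) we can replace the potentials by fixed elements of $\cH$ with a uniformly small error. It follows that
\begin{equation}\label{dual}
E(\chi)-\int\f_\chi\,d\mu\le\|\mu\|_L
\end{equation}
for $\mu$ of finite energy carried by $\V$, with equality if $\mu=\MA(\chi)$.

Put $H(\chi)=\int A\,\MA(\chi)$. The Mabuchi functional is $M=H+E_K+\bar sE$. It is lsc, translation invariant and homogeneous, and $|E_K+\bar sE|\le CJ$. The pair is K-semistable if and only if $M\ge0$ on $\cH$ \cite{BHJ}. If $H(\chi)<\infty$, then $\MA(\chi)$ is carried by $\V$, and with $C_0=(n+1)\kappa+\bar s$ we have
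\begin{gather}
E(\chi')-E(\chi)\le\int(\f_{\chi'}-\f_\chi)\,\MA(\chi)\qquad(\chi'\in\hN),\label{concave}\\
M(\chi)=\int(A-\kappa\f_\chi)\,\MA(\chi)+C_0E(\chi)-E_\Theta(\chi).\label{CT}
\end{gather}

A dimension count gives $d_1(\chi\wedge\eta,\chi'\wedge\eta)\le d_1(\chi,\chi')$, so $\wedge$ extends to $\hN$. We write $\chi\le\chi'$ if $\chi\wedge\chi'=\chi$. The map $\DHm$ is $1$-Lipschitz for the Wasserstein distance, so it extends as well, and $\DHm_\chi$ is supported in $(-\infty,b(\chi)]$. Potentials, $E_\Theta$, and integrals of nondecreasing functions against $\DHm$ are all monotone for $\le$.

\subsubsection{Mean value estimate}

\begin{lem}\label{mean}
Let $\chi\in\hN$. On $\V$ we have
\[ (b(\chi)-\f_\chi)^{n+1}\le CJ(\chi)A^n. \]
If $\chi$ is a state, we also have $-\f_\chi\le1+n\log^+(A/\alpha)$.
\end{lem}

\begin{proof}
We claim that for $v\in\V$ and $x>0$,
\[ \DHm_\chi\big((-\infty,\f_\chi(v)+x]\big)\ge\min\{1,\alpha x/A(v)\}^n. \]
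The claim passes to limits, so assume $\chi\in\N$. Take $s_0\in R_d$ with $v(s_0)=0$, and a positive rational $r\le\min\{1,\alpha x/A(v)\}$. Every nonzero element of $s_0^{(1-r)m/d}R_{rm}\subset R_m$ has $v\le mx$, hence $\chi\le m(\f_\chi(v)+x)$. Counting dimensions gives the claim.

For the first inequality, take $x=(b(\chi)-\f_\chi(v))/2$ and use \eqref{izumi} and $J=\int(b-t)\,\DHm$. For the second, take $x=1$.
\end{proof}

\subsubsection{Envelope estimates}

\begin{lem}\label{siu}
Let $\chi\in\N$ and let $f$ be PL. Then
\begin{align*}
E(\IN(\f_\chi+\e f))&\ge E(\chi)+\e\int f\,\MA(\chi)-C\e^2,\\
E(\IN^{L+\e K}(\f_\chi+\e f))&\ge E(\chi)+\e\Big(\int f\,\MA(\chi)+E_K(\chi)+\bar sE(\chi)\Big)-C\e^2 .
\end{align*}
The constant $C$ and the allowed range of $\e$ depend on $f$ and on a bound for $|\f_\chi|$, but not otherwise on $\chi$.
\end{lem}

\begin{proof}
Using $\f_\chi^{(d)}\le\f_\chi$ and a translation, we may assume that $\f=\f_\chi\in\cH$ and $1\le\f\le C$. On a compactified model, $\f$ gives a nef class $\bar{\mathcal L}$. For $\theta=0$ or $K$, let $\mathcal F$ be the sum of the pullback of $\theta$ and the divisor of $f$. Write $\mathcal F=\mathcal F_1-\mathcal F_2$, with nef classes pulled back from a model depending only on $f$. Decomposing sections into weights and applying Siu's inequality \cite[Theorem 2.2.15]{Laz}, we get
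\begin{align*}
(n+1)\big((L+\e\theta)^n\big)\,E(\IN^{L+\e\theta}(\f+\e f))&=\mathrm{vol}(\bar{\mathcal L}+\e\mathcal F)\\
&\ge(\bar{\mathcal L}+\e\mathcal F_1)^{n+1}-(n+1)\e(\bar{\mathcal L}+\e\mathcal F_1)^n\cdot\mathcal F_2\\
&\ge\bar{\mathcal L}^{n+1}+(n+1)\e\,\bar{\mathcal L}^n\cdot\mathcal F-C\e^2.
\end{align*}
The constant is uniform, because $\bar{\mathcal L}$ lies below the nef class of the constant function $C$. Finally $\bar{\mathcal L}^n\cdot\mathcal F=(L^n)(\int f\,\MA(\f)+E_\theta(\f))$.
\end{proof}

\begin{lem}\label{contact}
Let $\Sigma\subset\V_k$ be compact and nonempty, let $g:\Sigma\to\R$ be lsc, and put $\eta=\IN_\Sigma(g)$. Let $\chi\in\hN$.
\begin{enumerate}
\item $\MA(\eta)$ is carried by $\{v\in\Sigma:\f_\eta(v)=g(v)\}$. In particular $H\le k$ on $\N_k$.
\item If $\chi\le\eta$ and $H(\chi)<\infty$, then $1_{\{\f_\chi=\f_\eta\}}\MA(\chi)\le\MA(\eta)$.
\item If $H(\chi\wedge\tau)<\infty$, then $\f_{\chi\wedge\tau}=\min\{\f_\chi,\tau\}$ almost everywhere for $\MA(\chi\wedge\tau)$.
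\end{enumerate}
\end{lem}

\begin{proof}
(1) Extend $g-\f_\eta\ge0$ by $\infty$ outside $\Sigma$. This function is lsc. If $f$ is a PL function below it, then $\IN(\f_\eta+\e f)\le\eta$, so $\int f\,\MA(\eta)\le0$ by Lemma \ref{siu}. Take the supremum over $f$.

(2) Let $f\ge0$ be PL and put $\eta_\e=\IN(\f_\eta-\e f)\le\eta$. The potential of $\chi\wedge\eta_\e$ is at most $\min\{\f_\chi,\f_\eta-\e f\}$. By \eqref{concave} and Lemma \ref{siu},
\[ \e\int_{\{\f_\chi=\f_\eta\}}f\,\MA(\chi)\le E(\chi)-E(\chi\wedge\eta_\e)\le d_1(\eta,\eta_\e)\le\e\int f\,\MA(\eta)+C\e^2. \]

(3) If $\chi\in\N_k$, then $\chi\wedge\tau=\IN_{\V_k}(\min\{\f_\chi,\tau\})$, and (1) applies. The general case follows from \eqref{limit} with $\Phi(x,y)=|\min\{x,\tau\}-y|$.
\end{proof}

\subsection{Convexity of the Mabuchi functional}

\subsubsection{Adjoint filtrations}

For $\chi\in\N$ we put
\[ \chi^\e=\IN^{L+\e K}(\f_\chi+\e A),\qquad M_\e(\chi)=\frac{E(\chi^\e)-E(\chi)}\e . \]

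\begin{prop}\label{flow}
For every $\chi\in\N$, we have $M_\e(\chi)\to M(\chi)$ as $\e\to0$.
\end{prop}

\begin{proof}
Put $\mu=\MA(\chi)$. For PL $f\le A$, Lemma \ref{siu} gives
\begin{equation}\label{low}
M_\e(\chi)\ge\int f\,d\mu+E_K(\chi)+\bar sE(\chi)-C\e .
\end{equation}
So $\liminf M_\e(\chi)\ge M(\chi)$. If $H(\chi)<\infty$, apply \eqref{dual} to $\chi^\e$ and its equality case to $\chi$. This gives
\begin{equation}\label{up}
M_\e(\chi)\le H(\chi)+(\|\mu\|_{L+\e K}-\|\mu\|_L)/\e,
\end{equation}
and we conclude by (P3).
\end{proof}

From now on we put $h(t)=-e^{-t}$ and
\[ Z(\chi)=\int e^{-t}\DHm_\chi,\qquad Q(\chi)=-\int te^{-t}\DHm_\chi,\qquad W(\chi)=\int_\R M(\chi\wedge\tau)e^{-\tau}d\tau . \]
Let $J_\tau(\chi)=\tau-E(\chi\wedge\tau)=\int(\tau-t)_+\DHm_\chi$. Fubini's theorem gives
\begin{equation}\label{fubini}
Z=\int_\R J_\tau\,e^{-\tau}d\tau,\qquad Q=\int_\R J_\tau\,(2-\tau)e^{-\tau}d\tau .
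\end{equation}
Since $M(\chi\wedge\tau)\ge H(\chi\wedge\tau)-CJ_\tau(\chi)$, the integral $W$ is well defined when $Z<\infty$. When $Q<\infty$ as well, we have
\begin{equation}\label{F}
F(T,\bullet)=\bar s+\frac{W+TQ}{Z}-T\log Z .
\end{equation}

\begin{prop}\label{tomo}
We have $W(\chi)\le M(h(\chi))$ for $\chi\in\N$, with equality if $\chi$ is Lipschitz.
\end{prop}

\begin{proof}
For $\lambda<b=b(\chi)$, put
\begin{equation}\label{order}
o_\lambda(v)=\inf\{v(s)/m:\ m\ge1,\ s\in R_m\setminus0,\ \chi(s)\ge m\lambda\}.
\end{equation}
This is convex and nondecreasing in $\lambda$, and vanishes for $\lambda\ll0$. Also $\f_\chi=\sup_{\lambda<b}(\lambda-o_\lambda)$.

Let $w\ge0$ be a homogeneous function on $\V$. We claim that $w+\f_\chi\ge\lambda$ on $\V$ if and only if $w\ge o_\lambda$ on $\V$. One direction is clear. Suppose $w(v)<o_\lambda(v)$, and let $1/r>0$ be a subgradient of $o_\bullet(v)$ at $\lambda$. Then $\f_\chi(rv)=\lambda-ro_\lambda(v)<\lambda-w(rv)$, which proves the claim. Thus for a nonzero section $s$ of $m(L+\e K)$,
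\[ \chi^\e(s)/m=\sup\{\lambda<b:\ v(s)/m+\e A(v)\ge o_\lambda(v)\text{ for all }v\in\V\}. \]

This formula shows that $h(\chi)^\e=h(\chi^\e)$ and $(\chi\wedge\tau)^\e=\chi^\e\wedge\tau$. Applying the first identity of \eqref{fubini} to $\chi$ and $\chi^\e$, we get
\[ M_\e(h(\chi))=\int_\R M_\e(\chi\wedge\tau)e^{-\tau}d\tau . \]
The function $M_\e(\chi\wedge\tau)$ vanishes for $\tau\ll0$. By \eqref{low} with $f=0$, it is bounded below uniformly in $\e$ and $\tau$. If $\chi\in\N_k$, it is also bounded above, by \eqref{up} and (P3), since $\chi\wedge\tau\in\N_k$. Apply Fatou's lemma in general, and dominated convergence in the Lipschitz case.
\end{proof}

\subsubsection{Convexity along geodesics}

Two norms $\nu_0,\nu_1$ on a finite dimensional space have a common orthogonal basis. Let $[\nu_0,\nu_1]_t$ be the norm which is diagonal in this basis with values $(1-t)\nu_0+t\nu_1$. It is the smallest norm lying above the function $(1-t)\nu_0+t\nu_1$. So it is independent of the basis and monotone in $\nu_0,\nu_1$.

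More generally, let $\chi,\chi'\in\N$, and let $\Phi$ be concave on $\R^2$ and nondecreasing in each variable. The values $m\Phi(\chi/m,\chi'/m)$ on a common orthogonal basis of $R_m$ define in the same way a norm $\Phi(\chi,\chi')$. These norms form a filtration, as one checks on products of basis vectors.

\begin{lem}\label{adjoint}
Let $N,P$ be line bundles with $P$ ample and $N-K\sim_\Q cP$, where $c\in\Q_{>0}$. Let $\sigma_1,\dots,\sigma_r$ be nonzero sections of $P$ without common zero, and let $\ell_j$ be affine functions on $[0,1]$. Define norms on $H^0(X,N)$ by
\[ \nu_t(s)=\inf_{v\in\V}\{v(s)+\phi_t(v)+A(v)\},\qquad \phi_t(v)=c\max_j\{\ell_j(t)-v(\sigma_j)\}. \]
Then $\nu_t\le[\nu_0,\nu_1]_t$.
\end{lem}

\begin{proof}
The norms depend continuously on the factor $c$ in $\phi_t$. So we may decrease it and assume that $N-K-cP$ is ample. Fix $t$, a section $s\ne0$ and $\lambda<\nu_t(s)$. Choose $a_j\in\Q$ with $\lambda<c(a_j+\ell_j(t))<\nu_t(s)$, and an integer $e>0$ with all $ea_j\in\mathbb Z$. After rescaling valuations, the definition of $\nu_t$ gives
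\begin{equation}\label{strict}
v(s)+A(v)>c\min_j\{v(\sigma_j)+ea_j\}\qquad(v\in\V).
\end{equation}

On a model $Y$, put $G_j=\rho^*\mathrm{div}(z^{ea_j}\sigma_j)$, and let $G_{\ge j}$ be the coefficientwise minimum of $G_j,\dots,G_r$. Choose $Y$ so that these divisors and $\Gamma$ lie in one snc divisor, and so that the fractional ideals generated by $(z^{ea_i}\sigma_i)_{i\ge j}$ are invertible. Then $\rho^*P-G_{\ge j}$ is base point free, and the effective divisors $G_j-G_{\ge j}$ and $G_{\ge j+1}-G_{\ge j}$ have disjoint supports.

Write $\mathcal O\langle G\rangle=\mathcal O_Y(\rho^*N-\lfloor\Gamma+G\rfloor)$. If $G$ is a nonnegative rational combination of the $G_j$ and $G_{\ge j}$ with total weight $c$, then $c\rho^*P-G$ is nef over $\A^1$. Kawamata--Viehweg vanishing then gives $H^1(\mathcal O\langle G\rangle)=0$. By \eqref{strict} along $z=0$, and by the klt condition elsewhere, we have $s\in H^0(\mathcal O\langle cG_{\ge1}\rangle)$.

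Let $j<r$ and $G'=\sum_{i<j}c_iG_i$, with rational $c_i\ge0$ and $c'=c-\sum c_i\ge0$. Put $\mathcal L=\mathcal O\langle G'+c'G_{\ge j}\rangle$ and $\mathcal L_u=\mathcal O\langle G'+uG_j+(c'-u)G_{\ge j+1}\rangle$. We claim that
\[ H^0(\mathcal L)=\sum_{u\in[0,c']\cap\Q}H^0(\mathcal L_u). \]
Indeed, $\mathcal L_u=\mathcal L(-D_u-D'_u)$, where $D_u$ and $D'_u$ are supported on the two disjoint divisors above. Here $D_u$ increases from $D_0=0$, and $D_u'$ decreases to $D'_{c'}=0$. Let $0=u_0<\dots<u_l=c'$ be rational numbers which include all the jumps. For $u_i<u<u_{i+1}$ we have $D_u=D_{u_i}$ and $D'_u=D'_{u_{i+1}}$. So the sequence
\[ 0\to\mathcal L_{u_{i+1}}\to\mathcal L(-D_{u_{i+1}})\oplus\mathcal L_u\to\mathcal L(-D_{u_i})\to0 \]
is exact, and it stays exact on global sections by the vanishing. Since $\mathcal L(-D_{c'})=\mathcal L_{c'}$, the claim follows.

Apply the claim for $j=1,\dots,r-1$. All the spaces of sections are $\C^*$-stable subspaces of $H^0(X,N)[z^{\pm1}]$. Taking weight zero parts, we can write $s$ as a finite sum of nonzero $s_i\in H^0(X,N)$ with
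\[ s_i\in H^0\Big(\mathcal O\Big\langle\sum\nolimits_jc_{ij}G_j\Big\rangle\Big),\qquad c_{ij}\ge0,\qquad\sum\nolimits_jc_{ij}=c. \]
Thus $(Y,\Gamma+\sum_jc_{ij}G_j-\rho^*\mathrm{div}\,s_i)$ is sub-klt. Along the strict transform of $X\times0$, this says $\sum_jc_{ij}a_j<0$. Over $z\ne0$, it gives $v(s_i)+A(v)\ge\sum_jc_{ij}v(\sigma_j)$ on $\V$. Hence $\nu_\tau(s_i)\ge\sum_jc_{ij}\ell_j(\tau)$ for $\tau=0,1$, and
\[ [\nu_0,\nu_1]_t(s_i)\ge\sum\nolimits_jc_{ij}\ell_j(t)>\lambda. \]
So $[\nu_0,\nu_1]_t(s)>\lambda$.
\end{proof}

\begin{thm}\label{convex}
For $\eta_0,\eta_1\in\N$, $t\in(0,1)$ and $\eta_t=[\eta_0,\eta_1]_t$, we have
\[ M(\eta_t)\le(1-t)M(\eta_0)+tM(\eta_1). \]
\end{thm}

\begin{proof}
Fix $\e$ and a large $d$. Take $m$ so divisible that $N=m(L+\e K)$ is a globally generated line bundle and $p=m\e$ is an integer greater than $1$. Put $\zeta_\tau=[\eta_0^\e,\eta_1^\e]_\tau$ on $H^0(X,N)$. Choose bases $(\sigma_j)$ of $R_d$ and $(e_l)$ of $H^0(X,N)$ which are orthogonal for all $\eta_\tau$ and all $\zeta_\tau$ respectively. Put
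\[ \f_\tau(v)=d^{-1}\max_j\{\eta_\tau(\sigma_j)-v(\sigma_j)\},\qquad\psi_\tau(v)=\max_l\{\zeta_\tau(e_l)-v(e_l)\}. \]
We have $N-K=\frac mpL+(1-\frac1p)N$. So Lemma \ref{adjoint} applies to $\phi_\tau=\frac mp\f_\tau+(1-\frac1p)\psi_\tau$, with the sections $\sigma_j^me_l^{d(p-1)}$ and $c=1/(pd)$. Let $\nu_\tau$ be the resulting norms.

For $\tau=0,1$ we have $\psi_\tau\le m\f_{\eta_\tau}+pA$. Hence $\phi_\tau+A\le m\f_{\eta_\tau}+pA$, and $\nu_\tau\le\zeta_\tau$. On the other hand $v(s)+\psi_t(v)\ge\zeta_t(s)$ for all $s$ and $v$. Therefore, on $H^0(X,N)\setminus0$,
\[ \tfrac1p\,\IN^{L+\e K}(\f_t+\e A)+\big(1-\tfrac1p\big)\zeta_t\le\nu_t\le[\nu_0,\nu_1]_t\le\zeta_t . \]
Thus $\IN^{L+\e K}(\f_t+\e A)\le\zeta_t$. Letting $m\to\infty$, we get
\[ E(\IN^{L+\e K}(\f_t+\e A))\le(1-t)E(\eta_0^\e)+tE(\eta_1^\e). \]

Now take a PL function $f\le A$, apply Lemma \ref{siu} to $\f^{(d)}_{\eta_t}\le\f_t$, and let $d\to\infty$. Since $E(\eta_t)$ is affine in $t$, we obtain
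\[ \int f\,\MA(\eta_t)+E_K(\eta_t)+\bar sE(\eta_t)-C\e\le(1-t)M_\e(\eta_0)+tM_\e(\eta_1), \]
with $C$ independent of $\e$. Let $\e\to0$, and then take the supremum over $f$.
\end{proof}

\subsection{Truncation and compactness}

\subsubsection{Truncation estimate}

Let $\chi\in\hN$, with potential $\f$ and $b=b(\chi)$. For $k>0$, the \emph{truncation of $\chi$ at level $k$} is
\[ \chi'=\IN_\Sigma(\f)\in\N_k,\qquad\Sigma=\{v\in\V:\ A(v)+\kappa(b-\f(v))\le k\}. \]
The set $\Sigma$ is compact and contains $\vt$, so $\chi'\le b$. If $\chi_j\in\N$ converges to $\chi$, then $\chi_j\le\IN_\Sigma(\f_{\chi_j})\to\chi'$. Hence $\chi\le\chi'$. We put
\[ \Delta(\tau)=E(\chi'\wedge\tau)-E(\chi\wedge\tau)=J_\tau(\chi)-J_\tau(\chi')\ge0 . \]
This equals $d_1(\chi,\chi')$ for $\tau\ge b$.

\begin{thm}\label{trunc}
Let $\tau\in\R$ and $\Lambda\ge0$. Assume that $A\ge\Lambda(b-\f)$ on $\{\f<\tau\}\setminus\Sigma$. Then
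\[ M(\chi'\wedge\tau)\le M(\chi\wedge\tau)-(\Lambda-C_0)\Delta(\tau). \]
\end{thm}

By \eqref{izumi}, we have $A\ge ck$ outside $\Sigma$. So by Lemma \ref{mean}, if $J(\chi)\le J_0$, the assumption holds for every $\tau$ with
\begin{equation}\label{Lambda}
\Lambda=c\,(k/J_0)^{1/(n+1)} .
\end{equation}

\begin{proof}
We may assume $b=0$, $\tau\le0$ and $H(\chi\wedge\tau)<\infty$. Let $\psi,\psi'$ be the potentials of $\chi\wedge\tau$ and $\chi'\wedge\tau$, and let $\mu,\mu'$ be their Monge--Amp\`ere measures. By \eqref{CT}, \eqref{concave} and the monotonicity of $E_\Theta$, it suffices to prove
\begin{equation}\label{goal}
\int(A-\kappa\psi)\,d\mu-\int(A-\kappa\psi')\,d\mu'\ge\Lambda\int(\psi'-\psi)\,d\mu .
\end{equation}
Put $\Omega=\{\psi<\psi'\}$. We have $\psi'\le\tau$ everywhere, and $\psi'\le\f$ on $\Sigma$. So by Lemma \ref{contact} (3), $\mu$-almost every $v\in\Omega$ satisfies
\begin{equation}\label{ae}
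\psi(v)=\f(v)<\tau,\qquad v\notin\Sigma,\qquad\text{and hence}\quad A(v)\ge-\Lambda\f(v).
\end{equation}

Suppose first that $-\kappa\tau>k$. Then $\f>\tau$ on $\Sigma$, so $\chi'\wedge\tau=\tau$ and $\mu'=\delta_{\vt}$. The left side of \eqref{goal} is then at least $\int A\,d\mu$, and \eqref{goal} follows from \eqref{ae}.

Suppose now that $-\kappa\tau\le k$. We have $\chi'\wedge\tau=\IN_\Sigma(g)$, where $g$ is the lsc function equal to $\tau$ at $\vt$ and to $\f$ elsewhere. By Lemma \ref{contact} (1), $A-\kappa\psi'-k\le0$ almost everywhere for $\mu'$. By Lemma \ref{contact} (2), $\mu'\ge1_{\V\setminus\Omega}\,\mu$. Therefore
\[ \int(A-\kappa\psi'-k)\,d\mu'\le\int_{\V\setminus\Omega}(A-\kappa\psi-k)\,d\mu . \]
Both measures have mass one, so the left side of \eqref{goal} is at least $\int_\Omega(A-\kappa\f-k)\,d\mu$.

Let $v$ satisfy \eqref{ae}, and choose $r\in(0,1)$ with $(A-\kappa\f)(rv)=k$. Then $rv\in\Sigma$, so
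\[ \psi'(v)\le\psi'(rv)\le\f(rv)\le r\f(v). \]
Using also $\f(rv)\ge\f(v)$, we obtain
\[ (A-\kappa\f)(v)-k\ge(1-r)A(v)\ge\Lambda\,(r\f(v)-\f(v))\ge\Lambda\,(\psi'(v)-\psi(v)). \]
This proves \eqref{goal}.
\end{proof}

\subsubsection{Rellich type compactness}

\begin{lem}\label{uniform}
For each $k$ there is $C_k$ such that $d_1(\chi,\f_\chi^{(d)})\le C_k/d$ for all $\chi\in\N_k$ and all $d\ge C_k$. If $X$ is smooth, then $\f_\chi^{(d)}$ converges uniformly on $X^{\mathrm{an}}$, so $\f_\chi$ is a continuous psh function.
\end{lem}

\begin{proof}
Let $\phi_d$ be defined as $\f^{(d)}_\chi$ but without rounding. The two differ by at most $1/d$, so we work with $\phi_d$ and assume $b(\chi)=0$. Constants may depend on $k$.

Take a resolution $\pi:X'\to X$. Since $(X,B)$ is klt, we have $A_{X'}\le CA$. Fix a sufficiently ample effective divisor $D$ on $X'$, an integer $a>0$, and a nonzero section $\sigma$ of $a\pi^*L-D$. If $X$ is smooth, take $X'=X$, $D\sim aL$ and $\sigma=1$.

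For $\lambda<0$, let $\mathfrak b_l$ be the base ideal on $X'$ of $\{s\in R_l:\chi(s)\ge l\lambda\}$. Let $\mathcal J=\mathcal J(\mathfrak b_\bullet^m)$ be the asymptotic multiplier ideal. With $o_\lambda$ as in \eqref{order}, we have by \cite{JM}
\[ m\,o_\lambda(v)-A_{X'}(v)\le v(\mathcal J)\le m\,o_\lambda(v). \]
The sheaf $\mathcal J\otimes\mathcal O(m\pi^*L+D)$ is globally generated, by Nadel vanishing and Castelnuovo--Mumford regularity \cite[Chapter 11]{Laz}.

For a section $s$ of this sheaf, we have $\sigma s\in R_{m+a}$. The left inequality on $\V_k$ and $\f_\chi\ge\lambda-o_\lambda$ give $\chi(\sigma s)\ge m\lambda-C$. Given $v\in\V$, choose $s$ with $v(s)=v(\mathcal J)$. Using the right inequality and taking the supremum over $\lambda$, we get
\[ (m+a)\,\phi_{m+a}(v)\ge m\f_\chi(v)-v(\sigma)-C . \]
Since $\phi_d\le\f_\chi$ and $\V$ is dense, this proves the assertion for smooth $X$.

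In general, let $\sigma'\in R_a$ be the product of $\sigma$ with a section defining $D$. The last inequality gives $\IN(\phi_{m+a})(\sigma'^{\,l}s)\ge\chi(s)-lC$ for $s\in R_{ml}$. As $l\to\infty$, the subspace $\sigma'^{\,l}R_{ml}\subset R_{(m+a)l}$ has relative codimension $O(1/m)$. All normalized jumping numbers are bounded, so $E(\IN(\phi_{m+a}))\ge E(\chi)-C/m$. We conclude because $\IN(\phi_{m+a})\le\chi$.
\end{proof}

Bounded subsets of $\N_k$ are not $d_1$-compact, since the centres of the valuations can move. The following substitute is enough for us.

\begin{thm}\label{compact}
Let $\chi_j\in\N_k$ with $b(\chi_j)$ bounded, and let $\lim$ denote the limit along a fixed free ultrafilter on $\mathbb N$. Then there is $\chi\in\N$ with
\[ \DHm_\chi=\lim\DHm_{\chi_j},\qquad M(\chi)\le\lim M(\chi_j),\qquad W(\chi)\le\lim W(\chi_j). \]
\end{thm}

\begin{proof}
Let $\mathbb K$ be the ultrapower of $\C$. It is algebraically closed and has the cardinality of $\C$. So it is isomorphic to $\C$ over a countable field of definition of $(X,B,L)$. All our invariants are algebraic, so it suffices to construct $\chi$ on the base change $X_{\mathbb K}$.

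The space $R_m\otimes\mathbb K$ is the ultrapower of $R_m$. We put $\chi([s_j])=\lim\chi_j(s_j)$. This is a filtration, since the $\chi_j/m$ are uniformly bounded by \eqref{izumi}. A sequence of orthogonal bases for the $\chi_j$ gives an orthogonal basis for $\chi$.

Let $f\le A$ be a PL function on $X_{\mathbb K}$, and write $f=r(\psi^+-\psi^-)$ with $\psi^\pm\in\cH$. Choose representatives of the sections defining $\psi^\pm$. For almost all $j$ they define uniformly bounded functions $\psi_j^\pm\in\cH$ on $X$. Put $f_j=r(\psi_j^+-\psi_j^-)$.

Fix $d$ and put $\phi_j=\f^{(d)}_{\chi_j}$. The rounded jumping numbers of $\chi_j$ on $R_d$ are the same for almost all $j$. Together with the limit basis, they define $\phi\in\cH$ on $X_{\mathbb K}$ with $|\phi-\f_\chi^{(d)}|\le1/d$.

The sections defining $\phi$ and $\psi^\pm$, and a model on which these functions are determined, are defined over a finitely generated $\C$-subalgebra of $\mathbb K$. The inclusion of this algebra is represented by a sequence of closed points of its spectrum, and every dense open subset contains almost all of these points. At almost all of them, the data specialize to $\phi_j$, $\psi_j^\pm$ and a model with the same discrepancies and intersection numbers. Hence, for almost all $j$,
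\[ f_j\le A,\quad E(\phi_j)=E(\phi),\quad E_K(\phi_j)=E_K(\phi),\quad\int f_j\,\MA(\phi_j)=\int f\,\MA(\phi). \]

Now let $d\to\infty$. Then $\phi\to\chi$, and $\phi_j\to\chi_j$ uniformly in $j$ by Lemma \ref{uniform}. By (P2), we obtain $E(\chi)=\lim E(\chi_j)$, $E_K(\chi)=\lim E_K(\chi_j)$ and
\[ \int f\,\MA(\chi)=\lim\int f_j\,\MA(\chi_j)\le\lim H(\chi_j). \]
Taking the supremum over $f$ gives $M(\chi)\le\lim M(\chi_j)$.

Finally, let $g$ be a smooth concave function with $g'>0$. On a bounded interval it is the minimum of its tangent lines, whose slopes are bounded. So the $g(\chi_j)$ lie in a fixed $\N_{k'}$. Their limit in the above sense is $g(\chi)$. Hence $\int g\,\DHm_\chi=\lim\int g\,\DHm_{\chi_j}$ for all such $g$, which determines $\DHm_\chi$. For $g=h$, Proposition \ref{tomo} gives $W(\chi)\le M(h(\chi))\le\lim M(h(\chi_j))=\lim W(\chi_j)$.
\end{proof}

\subsubsection{Approximation by test configurations}

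\begin{prop}\label{reg}
For $\chi\in\N_k$, there is a uniformly bounded sequence $\psi_j\in\cH$ with $\psi_j\to\chi$, $M(\psi_j)\to M(\chi)$ and $W(\psi_j)\to W(\chi)$.
\end{prop}

\begin{proof}
Put $\f=\f_\chi$ and $\phi=(1-\kappa\e)\f^{(d)}_\chi\in\cH$. We first show that $\IN(\phi+\e A)$ lies in $\cH$.

Let $\phi$ be given by a divisor $D$ on a model $Y$. Obtain $\Gamma'$ from $\Gamma$ by raising the coefficients along $z=0$ to $1$, and the other negative coefficients to $0$. The horizontal part of $\Gamma'-\Gamma$ is exceptional. Its vertical part defines a PL function $f\le A$ which equals $A$ at the $v_i$. Hence $\IN(\phi+\e A)=\IN(\phi+\e f)$, and the Rees algebra of this filtration is the section ring of
\[ \rho^*L+D+\e(\Gamma'-\Gamma)\sim_\Q\e\big(K_Y+\Gamma'-\delta\,\mathrm{div}\,z\big)+\big((1-\kappa\e)\rho^*L+D+\e\rho^*\Theta\big). \]
The pair $(Y,\Gamma'-\delta\,\mathrm{div}\,z)$ is klt for small rational $\delta>0$, and the last bracket is semiample and big over $\A^1$. By the finite generation of klt adjoint rings \cite{BCHM}, this ring is finitely generated. So $\IN(\phi+\e A)$ is an element $\psi\in\cH$. It satisfies $\phi\le\psi\le\phi+\e A$ and $\psi\le\phi(\vt)$.

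By Lemma \ref{contact} (1), applied to the finite set of the $v_i$, we have $\psi=\phi+\e A$ almost everywhere for $\MA(\psi)$. Two applications of \eqref{concave} give
\[ \e H(\psi)\le E(\psi)-E(\phi),\qquad E(\psi)\le E(\chi)+\e H(\chi)-\kappa\e\int\f\,\MA(\chi). \]
The function $r\mapsto E(r\f_\chi^{(d)})$ is a polynomial of degree at most $n+1$, bounded on $[0,1]$ uniformly in $d$. Its derivative at $1$ is $\int\f_\chi^{(d)}\MA(\f_\chi^{(d)})$. So for $d$ sufficiently divisible in terms of $\e$,
\[ E(\phi)=E(\chi)-\kappa\e\int\f\,\MA(\chi)+O(\e^2). \]
Thus $\e H(\psi)\le d_1(\psi,\phi)\le\e H(\chi)+O(\e^2)$. Letting $\e\to0$, we get $\psi_j\to\chi$. Since $H$ is lsc, we also get $H(\psi_j)\to H(\chi)$.

For a Lipschitz filtration $\eta$, Lemma \ref{contact} (2) and (3) show that the measure $\nu=\MA(\eta)+\delta_{\vt}-\MA(\eta\wedge\tau)$ is nonnegative. Both terms on the right of $H(\eta)=H(\eta\wedge\tau)+\int A\,d\nu$ are therefore lsc in $\eta$. Hence $H(\psi_j\wedge\tau)\to H(\chi\wedge\tau)$ for every $\tau$, and $H(\psi_j\wedge\tau)\le H(\psi_j)$. Dominated convergence gives $W(\psi_j)\to W(\chi)$.
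\end{proof}

\section{Optimizers}

\subsection{Optimizers for the free $\mu$-energy}

\subsubsection{Regularity and existence}

The trivial state has $F(T,0)=\bar s$, so only states with $F\le\bar s$ matter.

\begin{prop}\label{apriori}
For each $T\in\R$ there is $k>0$ with the following property. If $\chi$ is a state with $F(T,\chi)\le\bar s$, then its truncation $\chi'$ at level $k$ satisfies
\[ F(T,\chi')\le F(T,\chi)-d_1(\chi,\chi'). \]
\end{prop}

\begin{proof}
Constants may depend on $T$. We write $\f,b,J_\tau,W,Q$ for the quantities of $\chi$, and use primes for those of $\chi'$. By assumption $W$ and $Q$ are finite, and $W+TQ\le0$. Since $Z(\chi)=1$, we have $Q\ge0$ and $b\ge0$.

We first show that $b\le C$. Suppose $b\ge4$, and let $\f(v)<\tau\le3$. Then $A(v)\ge\alpha b/4\ge\alpha$ by \eqref{izumi}, and so $4-\f(v)\le CA(v)^{1/3}$ by Lemma \ref{mean}. Hence
\[ A(v)\ge cb^{1/3}(4-\f(v))^2\ge cb^{1/3}(4-\tau)(\tau-\f(v)). \]
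By Lemma \ref{contact} (3) and \eqref{concave}, this gives $H(\chi\wedge\tau)\ge cb^{1/3}(4-\tau)J_\tau$ for $\tau\le3$.

Put $I=\int_{-\infty}^3(4-\tau)J_\tau e^{-\tau}d\tau$. By \eqref{fubini}, $Q\le I<\infty$. Since $J_\tau\le\tau+1$ for $\tau\ge0$ and $Z(\chi)=1$, we also have $I\ge1-5e^{-3}>1/2$. Now
\[ 0\ge W+TQ\ge(cb^{1/3}-|T|)\,I-C, \]
which bounds $b$.

Let $k\ge1$. Outside $\Sigma$ we have $A\ge ck$, and so $1+b-\f\le CA^{1/3}$ by Lemma \ref{mean}. Put $\tau_-=\max\{-\tau,0\}$. On $\{\f<\tau\}$ we have $\tau_-\le b-\f$. So Theorem \ref{trunc} applies with $\Lambda=ck^{1/3}(1+\tau_-)$. Integrating in $\tau$, we get
\[ W'\le W-(ck^{1/3}-C)D,\qquad D=\int_\R(1+\tau_-)\Delta(\tau)e^{-\tau}d\tau . \]
Here $D<\infty$, because $\Delta(\tau)\le J_\tau$.

Recall that $\Delta(\tau)=d_1(\chi,\chi')$ for $\tau\ge b$, and that $b\le C$. With \eqref{fubini}, this gives
\[ d_1(\chi,\chi')\le CD,\qquad|Q-Q'|\le CD,\qquad0\le1-Z'\le D. \]
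Since $Z'\ge e^{-b}$, we also have $|\log Z'|\le CD$. For large $k$,
\[ W'+TQ'\le W+TQ-(ck^{1/3}-C)D\le0, \]
and division by $Z'\le1$ can only decrease the left side. By \eqref{F}, we conclude that $F(T,\chi')\le F(T,\chi)-(ck^{1/3}-C)D$. Take $k$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}: existence and (1)]
By Proposition \ref{apriori}, every minimizer equals its truncation, and so lies in $\N_k$. Lemma \ref{uniform} gives continuity for smooth $X$.

By the same proposition, there is a minimizing sequence of states in $\N_k$. These satisfy $0\le b\le k/\alpha$ by \eqref{izumi}, so their measures $\DHm$ are supported in a fixed interval. The limit provided by Theorem \ref{compact} is a state, and it is a minimizer by \eqref{F}. Proposition \ref{reg} shows that the minimum is the infimum over $\cH$.
\end{proof}

\subsubsection{Uniqueness for $T\ge0$}

We use the analogue for filtrations of the `log linear exp' path of \cite{Ino3}.

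\begin{proof}[Proof of Theorem \ref{A} (2) and (3)]
Let $\chi,\chi'$ be two minimizing states. They are Lipschitz by (1). Put
\[ \eta=\Phi(\chi,\chi')\in\N,\qquad\Phi(x,y)=-\log\frac{e^{-x}+e^{-y}}2 . \]
Then $h(\eta)=[h(\chi),h(\chi')]_{1/2}$, so $\eta$ is a state. By Proposition \ref{tomo} and Theorem \ref{convex},
\[ W(\eta)\le M(h(\eta))\le\tfrac12M(h(\chi))+\tfrac12M(h(\chi'))=\tfrac12W(\chi)+\tfrac12W(\chi'). \]
The function $u\log u$ is uniformly convex on compact subsets of $(0,\infty)$. Computing in common orthogonal bases, we get
\[ S(\eta)\ge\tfrac12S(\chi)+\tfrac12S(\chi')+c\,d_1(\chi,\chi')^2 \]
for some $c>0$. If $T>0$, these two inequalities force $\chi=\chi'$.

Let $T=0$. Apply Theorem \ref{compact} to a sequence of minimizing states whose entropies tend to the supremum. This produces a minimizing state of largest entropy. If $\chi$ and $\chi'$ are two such states, then $\eta$ is again a minimizer, and the second inequality forces $\chi=\chi'$.
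\end{proof}

\subsection{The optimizer for the normalized Donaldson--Futaki invariant}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose $G(\chi)\le0$. Then $\frac12\|\chi\|^2\le CJ(\chi)\le C\|\chi\|$, so $J(\chi)$ and $b=b(\chi)$ are bounded. Let $\chi'$ be the truncation at level $k$. The function $t^2/2-bt$ decreases for $t\le b$, so
\[ \tfrac12\|\chi'\|^2\le\tfrac12\|\chi\|^2+b\,d_1(\chi,\chi'). \]
Apply Theorem \ref{trunc} with $\tau=b$, using \eqref{Lambda}. For a large $k$ independent of $\chi$, we get $G(\chi')\le G(\chi)-d_1(\chi,\chi')$. As before, Theorem \ref{compact} gives a minimizer, every minimizer lies in $\N_k$, and Lemma \ref{uniform} gives continuity for smooth $X$.

For $\chi,\eta\in\N$, Theorem \ref{convex} and the parallelogram law in common orthogonal bases give
\begin{equation}\label{strong}
G([\chi,\eta]_{1/2})\le\tfrac12G(\chi)+\tfrac12G(\eta)-\tfrac18d_1(\chi,\eta)^2 .
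\end{equation}
So the minimizer $\ext$ is unique. By Proposition \ref{reg}, $G(\ext)=\inf_\cH G$.

Translating and scaling $\ext$ shows that $E(\ext)=0$ and $M(\ext)=-\|\ext\|^2$. Finally, if $M(\chi)<0$ and $\|\chi\|<\infty$, then $\min_{r>0}G(r\chi)=-\frac12(M(\chi)/\|\chi\|)^2$. The remaining assertions follow.
\end{proof}

\section{Dependence on temperature}

\subsection{The high temperature limit}

Put $\gamma(t)=1-e^{-t}-te^{-t}=t^2/2+O(t^3)$. For a state we have $-S=Q=\int\gamma\,\DHm$.

Let $\eta$ be a Lipschitz filtration. Then $M(\eta\wedge\tau)$ is bounded, vanishes for $\tau\ll0$, and equals $M(\eta)$ for $\tau\gg0$. For $r>0$ we have $W(r\eta)=r^2\int M(\eta\wedge\tau)e^{-r\tau}d\tau$. So $U(r\eta)$ and $S(r\eta)$ are smooth in $r>0$, and as $r\to0$,
\begin{equation}\label{expand}
U(r\eta)=\bar s+rM(\eta)+O(r^2),\qquad S(r\eta)=-\tfrac12r^2\|\eta-E(\eta)\|^2+O(r^3).
\end{equation}

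\begin{proof}[Proof of Theorem \ref{C}]
Let $T$ be large. Constants are now independent of $T$. Write $b,W,Q$ for the quantities of $\chi_T$. By Proposition \ref{tomo}, $TQ\le-W\le CJ(h(\chi_T))$. By (P1) and Pinsker's inequality,
\[ 1-e^{-b}=J(h(\chi_T))\le C\int|1-e^{-t}|\,\DHm_{\chi_T}\le C\sqrt Q . \]
Hence $\sqrt Q\le C/T$ and $b\le C/T$. Jensen's inequality gives $E(\chi_T)\ge0$, so $J(\chi_T)\le C/T$ as well.

Let $\chi'$ be the truncation of $\chi_T$ at level $k/T$. By Theorem \ref{trunc}, \eqref{Lambda} and \eqref{fubini},
\[ W'\le W-(ck^{1/(n+1)}-C)(1-Z'). \]
The function $\gamma(t)+be^{-t}$ decreases for $t\le b$, and $-Z'\log Z'\le1-Z'$. Therefore
\[ Q'-Z'\log Z'\le\int\gamma\,\DHm_{\chi'}\le Q+b(1-Z'). \]
Since $Tb\le C$, formula \eqref{F} gives
\[ Z'\,(F(T,\chi')-\bar s)\le F(T,\chi_T)-\bar s-(ck^{1/(n+1)}-C)(1-Z'). \]
The left side is at least $F(T,\chi_T)-\bar s$, because $\chi_T$ is a minimizer, $F(T,\chi_T)\le\bar s$ and $Z'\le1$. For a large fixed $k$ we conclude that $Z'=1$, that is, $\chi'=\chi_T$. So the filtrations $T\chi_T$ lie in $\N_k$ and are uniformly bounded.

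Put $\eta_T=T(h(\chi_T)+1)$. It is uniformly within $O(1/T)$ of $T\chi_T$, and $M(\eta_T)=TW$. By minimality and \eqref{expand},
\begin{align*}
G(\eta_T)&=T(F(T,\chi_T)-\bar s)+O(1/T)\\
&\le T(F(T,\ext/T)-\bar s)+O(1/T)=G(\ext)+O(1/T).
\end{align*}
By \eqref{strong}, we get $d_1(T\chi_T,\ext)=O(T^{-1/2})$. Enlarge $k$ so that $\ext\in\N_k$. By (P2) the potentials converge uniformly on $\V_k$, and so the filtrations converge uniformly.
\end{proof}

\subsection{The optimizer determines the temperature}

In \cite{Ino3}, strict monotonicity of the canonical entropy is called mildness. It is conjectured there for K-unstable systems, and it underlies the zeroth law of thermodynamics in that theory. For polarized klt pairs it follows from regularity.

\begin{cor}
If $(X,B,L)$ is not K-semistable, then $S(\chi_T)$ is strictly increasing in $T\in[0,\infty)$.
\end{cor}

\begin{proof}
Apply \eqref{expand} to an element $\eta\in\cH$ with $M(\eta)<0$. This shows that $\chi_T\ne0$ for every $T\ge0$.

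Let $0\le T<T'$, and suppose $\chi_T=\chi_{T'}=\chi$. Both $F(T,r\chi)$ and $F(T',r\chi)$ are critical at $r=1$, so $S(r\chi)$ is critical there too. But its derivative at $r=1$ is minus the variance of the probability measure $e^{-t}\DHm_\chi$, which is nonzero for a nontrivial state.

Hence $\chi_T\ne\chi_{T'}$, and $F(T',\chi_{T'})<F(T',\chi_T)$ by uniqueness. Adding the inequality $F(T,\chi_T)\le F(T,\chi_{T'})$, we obtain $(T'-T)(S(\chi_{T'})-S(\chi_T))>0$.
\end{proof}

\end{document}
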